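# Almost Free Groups: Smoothness and Transversals

Claude

*Autonomous unpublished manuscript*

This paper compares the cardinals in which there are almost free groups with those in which there are almost free abelian groups. Call an uncountable group, or abelian group, *almost free* if all its subgroups of smaller cardinality are free, or free abelian. We prove in ZFC that non-free examples of the two kinds occur in exactly the same cardinals.

Higman [6] found an almost free group of power $\aleph_1$ that is not free. Constructions in larger cardinals were given, among others, by Eklof [3] for abelian groups and by Mekler [10] for groups. Shelah [12] showed that there are no examples in singular cardinals. In [13] he proved that an abelian example exists in $\lambda$ if and only if compactness fails at $\lambda$ for transversals of families of countable sets, a statement written $\mathrm{NPT}(\lambda)$. He also proved that $\mathrm{NPT}(\lambda)$ yields a non-commutative example. The converse of this last implication was left open and, as far as we know, has remained so.

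Magidor and Shelah [9] proved $\mathrm{NPT}(\lambda)$ for all regular uncountable $\lambda<\aleph_{\omega^2+1}$. From large cardinals they obtained a model with no example of either kind in $\aleph_{\omega^2+1}$. Their argument derives the two compactness statements from a common reflection principle. It does not derive one from the other.

**Main Theorem.** *For every uncountable cardinal $\lambda$ and every integer $n\geq 1$, the following are equivalent.*

1. *$\mathrm{NPT}(\lambda)$.*
2. *There is an almost free abelian group of power $\lambda$ that is not free abelian.*
3. *There is an almost free group of power $\lambda$ that is not free.*
4. *There is a group of power $\lambda$ and cohomological dimension greater than $n$, all of whose smaller subgroups have cohomological dimension at most $n$.*

What is new is that (3) and (4) imply (1). We also derive $\mathrm{NPT}(\lambda)$ from the corresponding failure of compactness for projective modules over an arbitrary ring, for global dimension, and for projective groups in any variety of solvable groups.

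Abelianizing does not prove that (3) implies (2), since a non-free group can have a free abelianization. We use instead an idea that also appears in Baldwin and Shelah's treatment of smoothness [2]. Each member of a chain may be well placed in a larger model while the limit of the chain is not. The set of ordinals where this happens is an invariant modulo the closed unbounded filter. In [2] this is used to code a given stationary set into a model. We use it to decode. We take "well placed" to mean "direct summand", read off the stationary set, and repeat the analysis at each of its points until the failures are countable.

For almost free groups this invariant is Eklof's $\Gamma$-invariant (see [4]), and its iteration is Shelah's method of $\lambda$-systems [13]. Our addition is to apply the method to a map between direct sums instead of to a group. A left inverse of the map then chooses a point from each countable failure, and chooses no point uncountably often (Lemma 5.2). This requires nothing of the ring. In particular it applies to $\mathbb ZG$, which is as large as $G$, and the theorem of Stallings and Swan takes us back to free groups.

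Section 1 records the results we quote. Section 2 introduces splitting over a set and gives the basic example of nonsmoothness. Section 3 disposes of singular cardinals, and Section 4 defines the invariant at regular cardinals. Section 5 contains the main argument. Section 6 applies it to groups and modules, and Section 7 lists some problems.

## 1. Transversals and free groups

**1.1 Definition.** A *transversal* of an indexed family of sets is a one-to-one choice function. For uncountable $\lambda$, the statement $\mathrm{PT}(\lambda)$ says that a family of $\lambda$ countable sets has a transversal whenever all its subfamilies of size less than $\lambda$ do. Its negation is $\mathrm{NPT}(\lambda)$.

**1.2 Remark.** A family $\langle s_i:i\in I\rangle$ has a countable-to-one choice function if and only if $\langle s_i\times\omega:i\in I\rangle$ has a transversal.

**1.3 Fact** (Shelah [13]; see also [4, Chapter VII] and [9]). *Let $\lambda$ be uncountable. Then $\mathrm{NPT}(\lambda)$ holds if and only if there is a non-free almost free abelian group of power $\lambda$. If $\mathrm{NPT}(\lambda)$ holds, there is a non-free almost free group of power $\lambda$.*

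**1.4 Fact** (Stallings [14], Swan [15]). *A group is free if and only if its cohomological dimension over $\mathbb Z$ is at most $1$.*

**1.5 Fact** (Kaplansky [8]). *Over any ring, a direct summand of a direct sum of countably generated modules is a direct sum of countably generated modules.*

Rings have an identity, and modules are left modules. "Countable" includes finite. A *continuous chain* is an increasing well-ordered chain that takes unions at limit ordinals. We abbreviate "closed unbounded set" to *club*.

## 2. Splitting over a set

**2.1 Notation.** In Sections 2–5 we consider homomorphisms
$$d:\ L=\bigoplus_{y\in Y}L_y\ \longrightarrow\ P=\bigoplus_{x\in X}P_x$$
of modules over a ring $R$, where every $L_y$ and every $P_x$ is countably generated. For $b\subseteq Y$ and $s\subseteq X$, write $L_b$ and $P_s$ for the corresponding partial sums.

The *support* of a submodule of $L$ or of $P$ is the least set of indices whose partial sum contains it. A countably generated submodule has countable support. Let $\partial b\subseteq X$ be the support of $d(L_b)$. Then $\partial$ commutes with unions, and $|\partial b|\leq |b|+\aleph_0$.

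**2.2 Definition.**

1. A *splitting of $b$ over $s$* is a homomorphism $\rho:P\to L_b$ such that $\rho d$ is the identity on $L_b$ and $\rho(P_s)=0$. If one exists, $b$ is *split over $s$*. We omit "over $s$" when $s=\emptyset$.
2. We write $b\leq c$ if $b\subseteq c\subseteq Y$ and $c\setminus b$ is split over $\partial b$.
3. If $\rho$ is a splitting of $c$, a set $b\subseteq c$ is *$\rho$-closed* if $\rho(P_{\partial b})\subseteq L_b$.

Thus $Y$ is split exactly when $d$ has a left inverse.

**2.3 Example.** Let $R=\mathbb Z$. Let $L$ be free on $\{y_m:m<\omega\}$, let $P$ be free on $\{x_m,w_m:m<\omega\}$, and put
$$d(y_m)=x_m-2x_{m+1}+w_m.$$
Then $Y$ is split: send $w_m$ to $y_m$ and $x_m$ to $0$. Let $s=\{w_m:m<\omega\}$. Every finite subset of $Y$ is split over $s$. But $Y$ is not, because $P/(P_s+dL)\cong\mathbb Z[1/2]$ is not projective. So splitting over a set is not preserved by unions of chains. This is the failure of smoothness that concerns us.

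**2.4 Lemma.**

1. *If $b$ is split over $s$, $b'\subseteq b$ and $s'\subseteq s$, then $b'$ is split over $s'$.*
2. *The set $b$ is split over $s$ if and only if it is split over $s\cap\partial b$.*
3. *If $\rho$ is a splitting of $c$ and $b$ is $\rho$-closed, then $b\leq c'$ whenever $b\subseteq c'\subseteq c$.*
4. *If $b\leq c$ and $\rho$ is a splitting of $b$, then $c$ has a splitting that agrees with $\rho$ on $P_{\partial b}$.*

*Proof.* For (1), follow a splitting by the projection onto $L_{b'}$.

For the nontrivial direction of (2), precede a splitting over $s\cap\partial b$ by the projection of $P$ onto $P_{\partial b}$.

For (3), follow $\rho$ by the projection onto $L_{c'\setminus b}$. The composite kills $P_{\partial b}$.

For (4), let $\sigma$ be a splitting of $c\setminus b$ over $\partial b$, and put
$$\rho'=\sigma+\rho(1-d\sigma).$$
On $P_{\partial b}$ we have $\sigma=0$, so $\rho'=\rho$ there. In particular $\rho'd$ is the identity on $L_b$. For $l\in L_{c\setminus b}$ we have $\rho'dl=l+\rho(dl-dl)=l$. ∎

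**2.5 Lemma.**

1. *Let $\langle b_\alpha\rangle$ be an increasing chain with splittings $\rho_\alpha$. Suppose $\rho_\beta$ agrees with $\rho_\alpha$ on $P_{\partial b_\alpha}$ whenever $\alpha<\beta$. Then $\bigcup_\alpha b_\alpha$ has a splitting that agrees with each $\rho_\alpha$ on $P_{\partial b_\alpha}$.*
2. *Let $\langle b_\alpha\rangle$ be a continuous chain such that $b_0$ is split and $b_\alpha\leq b_{\alpha+1}$ for every $\alpha$. Then $\bigcup_\alpha b_\alpha$ is split.*

*Proof.* For (1), use $\rho_\alpha$ on $P_x$ when $x\in\partial b_\alpha$, and use $0$ on the remaining $P_x$. For (2), construct splittings as in (1) by induction, using Lemma 2.4(4) at successors and (1) at limits. ∎

## 3. A game for singular cardinals

The next lemma is an instance of Shelah's singular compactness theorem [12]. We give the proof for completeness. It follows the argument presented by Hodges [7].

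**3.1 Definition.** Let $\kappa$ be an infinite cardinal. The game $G(\kappa)$ has $\omega$ moves. At move $m$, Player I chooses $a_m\subseteq Y$ with $|a_m|\leq\kappa$. Player II then chooses $b_m\subseteq Y$ such that $a_m\subseteq b_m$, $|b_m|\leq\kappa$ and, if $m>0$, $b_{m-1}\leq b_m$. Player II wins if she is always able to move.

**3.2 Lemma.** *Suppose $\mu=|Y|$ is singular and every subset of $Y$ of power less than $\mu$ is split. Then $Y$ is split.*

*Proof.* We first show that Player II has a winning strategy in $G(\kappa)$ for each infinite $\kappa<\mu$. Otherwise Player I has one, since the game is closed [5].

Build a continuous chain $\langle c_\alpha:\alpha<\kappa^+\rangle$ of subsets of $Y$ of power at most $\kappa$ as follows. Let $c_0$ contain the opening move of his strategy. Let $c_{\alpha+1}$ contain its replies to all legal finite sequences of moves taken from $\{c_\beta:\beta\leq\alpha\}$. The union has power at most $\kappa^+<\mu$, so it has a splitting $\rho$. The set of $\alpha$ such that $c_\alpha$ is $\rho$-closed is a club. Choose $\alpha_0<\alpha_1<\cdots$ in it. By Lemma 2.4(3), Player II defeats the strategy by playing $c_{\alpha_0},c_{\alpha_1},\dots$. This is a contradiction.

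Now let $\theta=\operatorname{cf}\mu$. Fix an increasing continuous sequence of cardinals $\langle\mu_i:i<\theta\rangle$ with supremum $\mu$ and $\mu_0>\theta$. Write $Y=\bigcup_{i<\theta}a_i^0$ with $|a_i^0|=\mu_i$.

We play all the games $G(\mu_i)$ simultaneously. In the $i$th game Player I opens with $a_i^0$, and Player II chooses her moves $b_i^m$ by a winning strategy. After move $m$, fix for each $i$:

- a surjection $e_i^m:\mu_i\to b_i^m$;
- a splitting $\rho_i^m$ of $b_i^m$ that, if $m>0$, agrees with $\rho_i^{m-1}$ on $P_{\partial b_i^{m-1}}$.

The splittings exist by Lemma 2.4(4). Player I then plays a set $a_i^{m+1}$ of power $\mu_i$ that contains:

(a) $b_j^m$ for every $j\leq i$;

(b) $e_j^m(\xi)$ for every $j<\theta$ and $\xi<\min(\mu_i,\mu_j)$;

(c) the support of $\rho_{i+1}^m(P_x)$ for every $x\in\partial b_i^m$.

Put $b_i=\bigcup_m b_i^m$. These sets cover $Y$. They form an increasing chain by (a), and the chain is continuous by (b). By Lemma 2.5(1), $b_i$ has a splitting $\rho_i$ that agrees with each $\rho_i^m$ on $P_{\partial b_i^m}$.

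If $x\in\partial b_i$, then $x\in\partial b_i^m\cap\partial b_{i+1}^m$ for some $m$. By (c),
$$\rho_{i+1}(P_x)=\rho_{i+1}^m(P_x)\subseteq L_{b_i}.$$
So $b_i$ is $\rho_{i+1}$-closed, and hence $b_i\leq b_{i+1}$. By Lemma 2.5(2), $Y$ is split. ∎

## 4. Invariants

In this section $\lambda=|Y|$ is regular and uncountable. The definition below is the analogue of the complement of the smoothness set of [2].

**4.1 Definition.** A *representation* of $Y$ is a continuous chain $\underline Y=\langle Y_\alpha:\alpha<\lambda\rangle$ of sets of power less than $\lambda$ whose union is $Y$. Its *nonsmoothness set* is
$$\operatorname{ns}(\underline Y)=\{\delta<\lambda: Y_\delta\not\leq Y_\beta\text{ for some }\beta\text{ with }\delta<\beta<\lambda\}.$$

By Lemma 2.4(1), $\delta\notin\operatorname{ns}(\underline Y)$ exactly when $Y_\delta\leq c$ for every $c\supseteq Y_\delta$ of power less than $\lambda$. Any two representations agree on a club. So modulo the club filter the nonsmoothness set depends only on $d$ and the given decompositions.

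**4.2 Lemma.** *Suppose every subset of $Y$ of power less than $\lambda$ is split. Then $Y$ is split if and only if $\operatorname{ns}(\underline Y)$ is not stationary.*

*Proof.* If $\rho$ is a splitting of $Y$, then $Y_\delta$ is $\rho$-closed for a club of $\delta$. By Lemma 2.4(3), this club is disjoint from $\operatorname{ns}(\underline Y)$.

Conversely, if a club $C$ is disjoint from $\operatorname{ns}(\underline Y)$, apply Lemma 2.5(2) to $\langle Y_\delta:\delta\in C\rangle$. ∎

## 5. Nonsmoothness implies no transversal

We now characterize the maps $d$ that have a left inverse by a condition on choice functions. The characterization holds in ZFC, for every ring and in every cardinality.

**5.1 Definition.** An *obstruction* for $d$ is a pair $(b,s)$ of countable sets $b\subseteq Y$ and $s\subseteq X$ such that $b$ is not split over $s$. A family $\langle(b_i,s_i):i\in I\rangle$ of obstructions is *disjoint* if the $b_i$ are pairwise disjoint. It is *free* if $\langle s_i:i\in I\rangle$ has a countable-to-one choice function.

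In an obstruction, $b$ is nonempty. The set $s$ may be empty, and then no family containing $(b,s)$ is free.

**5.2 Lemma.** *Let $\langle(b_i,s_i):i\in I\rangle$ be a disjoint family of obstructions. If $\bigcup_{i\in I}b_i$ is split, the family is free.*

*Proof.* Let $\rho$ be a splitting of the union, and let $\pi_i$ be the projection of $L$ onto $L_{b_i}$. Then $\pi_i\rho$ is a splitting of $b_i$. Since $b_i$ is not split over $s_i$, there is $f(i)\in s_i$ with
$$\pi_i\rho(P_{f(i)})\neq0.$$
If $f(i)=x$, then $b_i$ meets the support of $\rho(P_x)$. This support is countable and the $b_i$ are disjoint. So $f$ takes the value $x$ only countably often. ∎

**5.3 Theorem.** *The map $d$ has a left inverse if and only if every disjoint family of obstructions for $d$ is free.*

*Proof.* One direction follows from Lemmas 2.4(1) and 5.2.

For the other, we show that if $Y$ is not split then some disjoint family of obstructions is not free. The proof is by induction on $\lambda=|Y|$, for all maps as in 2.1 simultaneously. We may replace $Y$ by a non-split subset of least cardinality, and so assume that all smaller subsets of $Y$ are split.

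**Case I.** $\lambda$ is countable. The single obstruction $(Y,\emptyset)$ forms a family that is not free.

**Case II.** $\lambda$ is singular. This is excluded by Lemma 3.2.

**Case III.** $\lambda$ is regular and uncountable. Fix a representation $\underline Y$. By Lemma 4.2, $\operatorname{ns}(\underline Y)$ is stationary. For each $\delta$ in this set choose $\beta(\delta)>\delta$ such that
$$Z_\delta=Y_{\beta(\delta)}\setminus Y_\delta$$
is not split over $\partial Y_\delta$. Let $E$ be the set of limit ordinals $\delta\in\operatorname{ns}(\underline Y)$ such that $\beta(\gamma)<\delta$ for all $\gamma\in\operatorname{ns}(\underline Y)\cap\delta$. Then $E$ is stationary, and the sets $Z_\delta$ for $\delta\in E$ are pairwise disjoint.

For $\delta\in E$, let
$$d_\delta:L_{Z_\delta}\longrightarrow P_{X\setminus\partial Y_\delta}$$
be $d$ followed by the projection. A set $b\subseteq Z_\delta$ is split over $s$ with respect to $d_\delta$ exactly when it is split over $s\cup\partial Y_\delta$ with respect to $d$. In particular, $d_\delta$ has no left inverse.

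Since $|Z_\delta|<\lambda$, the induction hypothesis gives a disjoint family
$$\mathcal F_\delta=\langle(b_{\delta,i},s_{\delta,i}):i\in I_\delta\rangle$$
of obstructions for $d_\delta$ that is not free. Put
$$t_{\delta,i}=s_{\delta,i}\cup(\partial b_{\delta,i}\cap\partial Y_\delta).$$
This set is countable, and it has the same intersection with $\partial b_{\delta,i}$ as $s_{\delta,i}\cup\partial Y_\delta$ has. By Lemma 2.4(2), $(b_{\delta,i},t_{\delta,i})$ is an obstruction for $d$. Since $b_{\delta,i}\subseteq Z_\delta$, the family
$$\mathcal F=\langle(b_{\delta,i},t_{\delta,i}):\delta\in E,\ i\in I_\delta\rangle$$
is disjoint.

Suppose $f$ is a countable-to-one choice function for the sets $t_{\delta,i}$. Because $\mathcal F_\delta$ is not free, for each $\delta\in E$ there is $i_\delta$ with $f(\delta,i_\delta)\notin s_{\delta,i_\delta}$. Hence
$$f(\delta,i_\delta)\in\partial Y_\delta=\bigcup_{\gamma<\delta}\partial Y_\gamma.$$
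By Fodor's lemma there is a single $\gamma<\lambda$ such that $f(\delta,i_\delta)\in\partial Y_\gamma$ for $\lambda$ many $\delta$. But the preimage of $\partial Y_\gamma$ under $f$ has power at most $|\partial Y_\gamma|+\aleph_0<\lambda$. This contradiction shows that $\mathcal F$ is not free. ∎

**5.4 Corollary.** *Let $\lambda$ be uncountable and assume $\mathrm{PT}(\lambda)$. If $|Y|\leq\lambda$ and every subset of $Y$ of power less than $\lambda$ is split, then $Y$ is split.*

*Proof.* Let $\langle(b_i,s_i):i\in I\rangle$ be a disjoint family of obstructions. The $b_i$ are nonempty, so $|I|\leq\lambda$.

If $J\subseteq I$ and $|J|<\lambda$, then $\bigcup_{i\in J}b_i$ has power less than $\lambda$ and is split. By Lemma 5.2 and Remark 1.2, $\langle s_i\times\omega:i\in J\rangle$ has a transversal. By $\mathrm{PT}(\lambda)$, so does $\langle s_i\times\omega:i\in I\rangle$. Thus the given family is free, and Theorem 5.3 applies. ∎

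For the applications we restate this without the index sets.

**5.5 Theorem.** *Let $\lambda$ be uncountable and assume $\mathrm{PT}(\lambda)$. Over any ring, let $P$ be a direct sum of countably generated modules, and let $L$ be a submodule generated by at most $\lambda$ elements. Suppose that*

1. *$L$ is the union of a continuous chain of direct summands of $P$, and*
2. *every subset of $L$ of power less than $\lambda$ lies in a direct summand $K$ of $P$ with $K\subseteq L$.*

*Then $L$ is a direct summand of $P$.*

*Proof.* Each member of the chain has a complement in the next member, and this complement is a direct summand of $P$. By continuity, $L$ is the direct sum of these complements and the first member of the chain. By Fact 1.5, $L=\bigoplus_{y\in Y}L_y$ with each $L_y$ nonzero and countably generated. Since $L$ has at most $\lambda$ generators, $|Y|\leq\lambda$.

Let $d:L\to P$ be the inclusion. If $b\subseteq Y$ and $|b|<\lambda$, then $L_b$ has fewer than $\lambda$ generators. So it lies in some $K$ as in (2). A projection of $P$ onto $K$, followed by the projection of $L$ onto $L_b$, is a splitting of $b$. By Corollary 5.4, $d$ has a left inverse. ∎

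When $\lambda$ is regular and the chain has length $\lambda$, condition (2) follows from condition (1).

## 6. Groups and modules

### Cohomological dimension

Write $\operatorname{cd}_kG$ for the projective dimension of the trivial $kG$-module $k$.

**6.1 Theorem.** *Let $\lambda$ be uncountable and assume $\mathrm{PT}(\lambda)$. Let $k$ be a nonzero ring, $n\geq1$, and $G$ a group of power $\lambda$. If $\operatorname{cd}_kH\leq n$ for every subgroup $H$ of power less than $\lambda$, then $\operatorname{cd}_kG\leq n$.*

*Proof.* For a subgroup $H$, let $C_*(H)$ be the bar resolution of $k$ over $kH$. Thus $C_j(H)$ is free on $H^j$. Let $B_n(H)\subseteq C_n(H)$ be the submodule of boundaries. We have $\operatorname{cd}_kH\leq n$ if and only if $C_n(H)/B_n(H)$ is projective, that is, if and only if $B_n(H)$ is a direct summand of $C_n(H)$.

Put $P=C_n(G)$. Let $L(H)$ be the $kG$-submodule of $P$ generated by the boundaries of the elements of $H^{n+1}$. Then $L(G)=B_n(G)$ is generated by $\lambda$ elements.

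The module $kG\otimes_{kH}C_n(H)$ is the direct summand of $P$ spanned by $H^n$. The image of $kG\otimes_{kH}B_n(H)$ in it is $L(H)$. Hence $L(H)$ is a direct summand of $P$ whenever $|H|<\lambda$.

Enumerate $G$ in order type $\lambda$, and let $G_\alpha$ be the subgroup generated by the first $\alpha$ elements. The modules $L(G_\alpha)$ form a continuous chain with union $L(G)$. Also, every subset of $L(G)$ of power less than $\lambda$ lies in $L(H)$ for some subgroup $H$ of power less than $\lambda$. By Theorem 5.5, $B_n(G)$ is a direct summand of $C_n(G)$. ∎

**6.2 Proof of the Main Theorem.** By Fact 1.3, (1) and (2) are equivalent and imply (3). By Theorem 6.1 with $k=\mathbb Z$, (4) implies (1).

It remains to deduce (4) from (3). Let $G$ be as in (3). By Fact 1.4, $\operatorname{cd}_{\mathbb Z}G\geq2$, so $H^2(G,V)\neq0$ for some $G$-module $V$. Put $G'=G\times\mathbb Z^{n-1}$, and let the second factor act trivially on $V$. For any group $A$ and $A$-module $V$, with $\mathbb Z$ acting trivially,
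$$H^{j+1}(A\times\mathbb Z,V)\cong H^{j+1}(A,V)\oplus H^j(A,V).$$
Hence $H^{n+1}(G',V)\neq0$.

A subgroup of $G'$ of power less than $\lambda$ lies in $F\times\mathbb Z^{n-1}$ for some free subgroup $F$ of $G$. It therefore has cohomological dimension at most $n$. So $G'$ satisfies (4). ∎

### Modules

For the rest of this section, **$\lambda$ is regular and uncountable, and $\mathrm{PT}(\lambda)$ holds.**

A direct system $\langle M_\alpha:\alpha<\lambda\rangle$ is *continuous* if $M_\delta=\varinjlim_{\alpha<\delta}M_\alpha$ at each limit ordinal $\delta$. The maps need not be injective. For a class $\mathcal C$ of modules, $\operatorname{Add}\mathcal C$ is the class of direct summands of direct sums of members of $\mathcal C$.

**6.3 Theorem.** *Let $R$ be any ring and $\mathcal C$ a class of finitely presented $R$-modules. Let $M$ be the direct limit of a continuous system $\langle M_\alpha:\alpha<\lambda\rangle$ of modules in $\operatorname{Add}\mathcal C$, each with fewer than $\lambda$ generators. Then $M\in\operatorname{Add}\mathcal C$. In particular, if every $M_\alpha$ is projective, or pure-projective, then so is $M$.*

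*Proof.* We may take $M_0=0$. Put $M_\lambda=M$. For $\alpha\leq\lambda$, let
$$Q_\alpha=\bigoplus_{\beta<\alpha}M_{\beta+1},$$
and let $K_\alpha$ be the kernel of the canonical surjection $Q_\alpha\to M_\alpha$.

For $\alpha<\lambda$ this surjection splits. That is clear at successors. At a limit $\alpha$, every map from a finitely presented module to $M_\alpha$ factors through an earlier $M_{\beta+1}$, and so lifts to $Q_\alpha$. The same lifting property follows for maps from members of $\operatorname{Add}\mathcal C$, including the identity of $M_\alpha$.

Thus for $\alpha<\lambda$ the module $K_\alpha$ is a direct summand of $Q_\lambda$ with fewer than $\lambda$ generators. Continuity of the system makes these modules a continuous chain with union $K_\lambda$. By Fact 1.5, $Q_\lambda$ is a direct sum of countably generated modules. By Theorem 5.5, $K_\lambda$ is a direct summand of $Q_\lambda$. Hence $M\cong Q_\lambda/K_\lambda$ belongs to $\operatorname{Add}\mathcal C$. ∎

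**6.4 Corollary.** *Let $n\geq1$. Suppose the ring $R$ is the union of a continuous chain $\langle R_\alpha:\alpha<\lambda\rangle$ of subrings of power less than $\lambda$ and left global dimension at most $n$. Then $R$ has left global dimension at most $n$.*

*Proof.* By Auslander's theorem [1], it suffices to bound the projective dimension of each cyclic module $M$. Choose an exact sequence
$$0\to K\to F_{n-1}\to\cdots\to F_0\to M\to0$$
in which each $F_j$ is free of power at most $\lambda$. Write each term as the union of a continuous chain of $\lambda$ subsets of power less than $\lambda$. For $\alpha$ in a club, the $\alpha$th subsets form an exact sequence of $R_\alpha$-modules whose middle terms are free on parts of fixed bases of the $F_j$.

For such $\alpha$, the left term $K_\alpha$ is projective over $R_\alpha$. The projective $R$-modules $R\otimes_{R_\alpha}K_\alpha$ form a continuous system with limit $K$. By Theorem 6.3, $K$ is projective. ∎

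### Varieties of solvable groups

A group in a variety $\mathcal V$ is *projective in $\mathcal V$* if it is a retract of a $\mathcal V$-free group.

**6.5 Theorem.** *Let $\mathcal V$ be a variety of solvable groups. Suppose $G$ is the union of a continuous chain $\langle G_\alpha:\alpha<\lambda\rangle$ of subgroups of power less than $\lambda$, each projective in $\mathcal V$. Then $G$ is projective in $\mathcal V$.*

*Proof.* Let $\pi:F\to G$ be the canonical map from the $\mathcal V$-free group on the set $G$. Let $N$ be its kernel, and put $L=N/[N,N]$.

Let $R$ be the quotient of $\mathbb ZG$ by the ideal generated by the values in $G$ of the Fox derivatives of the laws of $\mathcal V$. Evaluating these laws in $F/[N,N]$ shows that $L$ is an $R$-module. Evaluating them in a semidirect product shows that $V\rtimes G\in\mathcal V$ for every $R$-module $V$.

Let $P$ be the free $R$-module with basis $\{e_g:g\in G\}$. The assignment $g\mapsto(e_g,g)$ on free generators extends to a homomorphism $F\to P\rtimes G$. Its first coordinate is a derivation $D:F\to P$, whose restriction to $N$ induces an $R$-linear map $d:L\to P$.

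Let $F_\alpha$ be the subgroup of $F$ generated by the free generators indexed by $G_\alpha$. Let $K_\alpha$ be the submodule of $L$ generated by the image of $N\cap F_\alpha$. The $K_\alpha$ form a continuous chain with union $L$.

Choose a homomorphic section $t_\alpha:G_\alpha\to F_\alpha$ of $\pi$. The map
$$u\longmapsto u\,t_\alpha(\pi u)^{-1}[N,N]$$
is a derivation $F_\alpha\to K_\alpha$. Define $\rho_\alpha:P\to K_\alpha$ by sending $e_g$ to the value of this derivation at the generator $g$ if $g\in G_\alpha$, and to $0$ otherwise. A derivation is determined by its values on generators, so this one equals $\rho_\alpha D$ on $F_\alpha$. Hence $\rho_\alpha d$ is the identity on $K_\alpha$.

It follows that $d$ is injective and that each $d(K_\alpha)$ is a direct summand of $P$. By Theorem 5.5, $d$ has a left inverse $\rho$. Then $\rho D$ induces a derivation $F/[N,N]\to L$ that is the identity on $L$. Its zero set is a subgroup complementing $L$, so $F/[N,N]\to G$ splits.

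Now let $E\to G$ be any surjection in $\mathcal V$, with kernel $A$. If $A$ is abelian, a lifting of $\pi$ to $E$ factors through $F/[N,N]$, so $E\to G$ splits. In general, first split $E/[A,A]\to G$. The preimage in $E$ of the resulting complement lies in $\mathcal V$ and maps onto $G$ with kernel $[A,A]$. Induction on the derived length of $A$ shows that $E\to G$ splits. Taking $E=F$ completes the proof. ∎

## 7. Problems

Lemma 5.2 uses projections onto direct summands, and each of our applications passes through a module. We have no substitute for these projections in an arbitrary variety. Almost free algebras in that generality are studied in [11].

**Question 1.** Suppose a variety in a countable language has a non-projective algebra of regular power $\lambda>\aleph_0$ that is the union of a continuous chain of smaller free subalgebras. Must $\mathrm{NPT}(\lambda)$ hold?

In Theorem 6.3, finite presentation is used to split $Q_\alpha\to M_\alpha$ at limit ordinals.

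**Question 2.** For chains of submodules, does Theorem 6.3 remain true when the members of $\mathcal C$ are only countably generated?
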